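\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fb}{\mathfrak b}
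\newcommand{\bq}{\mathbf q}
\newcommand{\br}{\mathbf r}
\newcommand{\bb}{\mathbf b}
\newcommand{\sX}{\mathsf X}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\hgt}{ht}

\title{On the $p$-class field towers of cyclic $p$-extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime and $k$ a number field not containing $\mu_p$. For a cyclic $p$-extension $K/k$, we consider the maximal unramified pro-$p$ extension of $K$ in which the ramified primes of $K/k$ split completely. Its Galois group is the non-abelian version of the group in Gerth's conjecture. We determine, unconditionally, the limiting distribution of this Galois group as $K$ varies over the cyclic extensions of a given degree. The extension is finite for $100\%$ of the fields $K$, and each finite group occurs with an explicit density of Cohen--Lenstra type. For $p\geq5$, towers of arbitrarily large finite length occur with positive density. The proof shows that the Frobenius elements in the local presentations of pro-$p$ Galois groups behave like random relators.
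\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K/\Q$ be cyclic of odd prime degree $p$. The classes of the ramified primes generate a subgroup of $\Cl(K)$ whose $p$-rank grows with the number of these primes. Gerth \cite{Ger84,Ger86} predicted that the quotient of the $p$-class group by this subgroup obeys a Cohen--Lenstra law. This was proved under GRH by Koymans and Pagano \cite{KP22}, using the method of \cite{Smi17}, and unconditionally by Smith \cite{Smi22}. The class group describes only the first layer of the $p$-class field tower. Liu \cite{Liu22} gave a presentation of the Galois group of the entire tower in which the only unknowns are lifts of the Frobenius elements at the ramified primes. In \cite[\S1.1]{Liu22}, Liu asked whether these elements are random, and suggested that a positive answer would lead to random group models like those of the non-abelian Cohen--Lenstra heuristics. In this paper, we find the non-abelian form of Gerth's law and prove it.

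Throughout, $p$ is an odd prime, $k$ is a number field with $\mu_p\not\subset k$, and $u$ is the rank of $\mathcal O_k^\times$. We fix a power $m>1$ of $p$ and put $\Gamma=\Z/m\Z$. A \emph{$\Gamma$-extension} of $k$ is a surjection $\chi:G_k\to\Gamma$, and we write $K$ for the field that it cuts out. Let $\cE(X)$ be the set of $\Gamma$-extensions whose conductor has norm at most $X$. Densities are limits of proportions in $\cE(X)$. When $m=p$, this is the ordering by discriminant. Our proofs apply equally to the ordering by the product of the ramified primes.

Let $K^\sharp$ be the maximal unramified pro-$p$ extension of $K$ in which every prime ramified in $K/k$ splits completely, and put
\[
G_\chi:=\Gal(K^\sharp/k),\qquad H_\chi:=\Gal(K^\sharp/K).
\]
Then $H_\chi^{\rm ab}$ is the quotient of the $p$-class group of $K$ by the classes of the ramified primes, and the derived length of $H_\chi$ is the length of the tower $K^\sharp/K$.

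A \emph{group over $\Gamma$} is a pro-$p$ group $G$ together with a surjection $\pi:G\to\Gamma$. We always write $H$ for $\ker\pi$, and the symbols $\simeq$, $\Sur$ and $\Aut$ refer to maps compatible with the surjections to $\Gamma$. Let $\cV$ be the class of finite groups over $\Gamma$ such that
\[
\text{every $g\in G\setminus H$ has the same order as $\pi(g)$.}
\]
For example, $\cV$ contains $B\times\Gamma$ for every finite group $B$ of exponent $p$. It also contains $M\rtimes\Gamma$ for every finite module $M$ over $R:=\Z_p[\zeta_m]$, where $1\in\Gamma$ acts as $\zeta_m$. For $G\in\cV$, we put
\[
d(G):=\dim_{\F_p}H^1(G,\F_p),\qquad
r(G):=\dim_{\F_p}\ker\Big(H^2(G,\F_p)\to\prod_C H^2(C,\F_p)\Big),
\]
where $C$ runs over the subgroups of order $p$ that are not contained in $H$.

\begin{theorem}\label{thm:main}
Let $G$ be a finite group over $\Gamma$. The density of $\Gamma$-extensions $\chi$ with $G_\chi\simeq G$ exists. It is $0$ if $G\notin\cV$, and for $G\in\cV$ it equals
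\[
\delta(G):=\frac{1}{|H|^{u}\,|\Aut(G)|}\prod_{i=1}^{\infty}\Big(1-p^{\,r(G)-d(G)-u-i}\Big).
\]
Moreover, the sum of $\delta(G)$ over the isomorphism classes in $\cV$ is $1$.
\end{theorem}

In particular, $K^\sharp/K$ is finite for $100\%$ of the fields $K$, whereas the ordinary $p$-class field tower is infinite for $100\%$ of them by the Golod--Shafarevich theorem. A finite group $G$ occurs with positive density if and only if $G\in\cV$ and $r(G)\leq d(G)+u$. We deduce Theorem~\ref{thm:main} from a computation of all the non-abelian moments.

\begin{theorem}\label{thm:moments}
Let $\mathcal S$ be a finite set of finite groups over $\Gamma$. There are subsets $\cE'(X)\subset\cE(X)$ with $\#\cE'(X)\sim\#\cE(X)$ such that, for every $G\in\mathcal S$,
\[
\lim_{X\to\infty}\frac1{\#\cE'(X)}\sum_{\chi\in\cE'(X)}\#\Sur(G_\chi,G)=
\begin{cases}|H|^{-u}&\text{if }G\in\cV,\\0&\text{otherwise.}\end{cases}
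\]
\end{theorem}

\begin{corollary}\label{cor:main}
\begin{enumerate}
\item For a finite $R$-module $M$, the density of $\chi$ such that $H_\chi^{\rm ab}$ is isomorphic to $M$ as a $\Gamma$-module is
\[
\frac{1}{|M|^{u+1}|\Aut_R(M)|}\prod_{i\geq u+2}(1-p^{-i}).
\]
\item Let $k=\Q$. Among the $\chi$ for which $H_\chi^{\rm ab}$ is $\F_p^2$ with trivial $\Gamma$-action, the tower $K^\sharp/K$ has length at least $2$ with relative density exactly $1/p$.
\item If $p\geq5$, then for every $t$ the tower $K^\sharp/K$ is finite of length at least $t$ for a positive density of $\chi$.
\end{enumerate}
\end{corollary}

\subsection{Distribution of class groups and class field towers}
For $k=\Q$ and $m=p$, Corollary~\ref{cor:main}(1) is Gerth's conjecture, and for general $k$ and $m=p$ it gives the same law as \cite[Thm.~1.12]{Smi22}. We do not use these results. For class groups of abelian extensions of larger degree, see the conjectures of \cite{Liu24} and the results of \cite{KL25}.

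Non-abelian Cohen--Lenstra laws have been conjectured at primes not dividing $[K:k]$ in \cite{BBH17,LWZB24,SW26}, on the evidence of computations and of theorems over function fields. Over number fields, moments are known for some individual non-abelian groups; see for example \cite{AK21}. To our knowledge, Theorem~\ref{thm:main} is the first determination of the limiting distribution of a whole non-abelian tower group in a family of number fields. For $m=p$, our measure is the limit of the random groups obtained from a free product of $n$ copies of $\Gamma$ by imposing $n+u$ Haar random relators (Remark~\ref{rmk:model}). This is the model suggested by the presentation in \cite[Thm.~1.2]{Liu22}, and it is a variant of the model of \cite{LW20}.

The restriction to cyclic $\Gamma$ is natural. For a tame $(\Z/p\Z)^2$-extension of $\Q$, genus theory shows that the rank of $\Gal(K^\sharp/K)$ grows with the number of non-cyclic decomposition groups. We do not treat base fields containing $\mu_p$, where reciprocity laws constrain the Frobenius elements, and our method says nothing about primes not dividing $[K:k]$.

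\subsection{Presentations and Frobenius elements}
We lift all Frobenius elements, once and for all, to a single free pro-$p$ group. The existence of a homomorphism $G_\chi\to G$ then becomes a system of word equations that makes sense for every set of primes. Suppose that $G$ has nilpotency class $s$, and let $s+1$ of the ramified primes vary. The equations modulo the last term of the lower central series are determined by quantities that each omit one of these primes, and the Cauchy--Schwarz inequality removes all such quantities. Among them are the Milnor invariants with repeated indices, about which we prove nothing. What remains is a Frobenius condition in a field of bounded degree.

Several ingredients have earlier sources. The decomposition of the family into boxes, the choice of variable primes adapted to a generic R\'edei matrix, and the principle that an alternating sum over a cube of fields is governed by a Frobenius element are due to Smith \cite{Smi17,Smi22}. Milnor invariants of primes were studied by Morishita \cite{Mor04}, and the reduced Magnus expansion is from \cite{Mil54}. The box norm inequality is from \cite{BNS92,Gow07}, and a trilinear estimate for R\'edei symbols appears in \cite{KS24}. Our passage from moments to densities is an instance of the inversion method of \cite{SW22}. The finiteness of the towers rests on a theorem of Khukhro \cite{Khu87}, which extends Kostrikin's solution of the restricted Burnside problem for exponent $p$.

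\subsection{Outline of the paper}
In \S\ref{S:notation}, we collect the tools that we quote. In \S\ref{S:pres}, we describe homomorphisms from $G_\chi$ by word equations. In \S\ref{S:boxes}, we divide the family into boxes and study the linear part of these equations. The main estimate, which concerns the non-linear part, is proved in \S\ref{S:higher}. We prove Theorem~\ref{thm:moments} in \S\ref{S:moments}, and Theorem~\ref{thm:main} and Corollary~\ref{cor:main} in \S\ref{S:dist}.

\section{Notation and preliminaries}\label{S:notation}

Homomorphisms are continuous and subgroups are closed. We write $\gamma_t(G)$ for the lower central series of $G$, and put $[a,b]=aba^{-1}b^{-1}$ and $[a_1,\dots,a_t]=[[a_1,\dots,a_{t-1}],a_t]$. The same bracket notation is used for Lie brackets in a ring. A prime of $k$ means a finite prime $\fq$, with norm $\Nm\fq$ and local unit group $U_\fq$. For a set $T$ of primes, $G_T(k)(p)$ is the Galois group of the maximal pro-$p$ extension of $k$ unramified outside $T$. We put $e(x)=\exp(2\pi ix)$ and write $\E$ for an average over a finite set.

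\begin{lemma}\label{lem:V}
\begin{enumerate}
\item A finite group $G$ over $\Gamma$ lies in $\cV$ if and only if $g^p=1$ whenever $\pi(g)=m/p$. The class $\cV$ is closed under quotients over $\Gamma$, fiber products over $\Gamma$, and subgroups surjecting onto $\Gamma$.
\item If $G\in\cV$, every central subgroup of $G$ contained in $H$ is killed by $p$.
\item The groups in $\cV$ with $H$ abelian are the groups $M\rtimes\Gamma$ with $M$ a finite $R$-module, and $|\Aut(M\rtimes\Gamma)|=|M|\,|\Aut_R(M)|$.
\item For $G\in\cV$, the order of $H$ is bounded in terms of $p$ and $|H^{\rm ab}|$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\pi(g)$ has order $m'>1$, then $g^{am'/p}$ maps to $m/p$ for some $a$ prime to $p$. This gives (1). Let $G\in\cV$ and $\pi(g)=m/p$. The equations $(xg)^p=g^p=1$ give
\begin{equation}\label{eq:split}
x\cdot gxg^{-1}\cdots g^{p-1}xg^{1-p}=1\qquad\text{for all }x\in H,
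\end{equation}
and (2) follows. Every element above $1\in\Gamma$ generates a complement to $H$. For abelian $H$, \eqref{eq:split} says exactly that $H$ is an $R$-module. An automorphism of $M\rtimes\Gamma$ is given by an element of $\Aut_R(M)$ and an arbitrary element above $1\in\Gamma$. This proves (3).

The identity \eqref{eq:split} says that conjugation by $g$ is a \emph{splitting automorphism} of $H$ of order dividing $p$. Khukhro's theorem (\cite{Khu87}, \cite[Ch.~7]{Khu93}) states that the nilpotency class of a finite $p$-group with such an automorphism is bounded in terms of $p$ and the number of generators. Since $\gamma_t(H)/\gamma_{t+1}(H)$ is a quotient of $(H^{\rm ab})^{\otimes t}$, we obtain (4).
\end{proof}

Let $Q=Q_1\times\dots\times Q_t$ be a product of non-empty finite sets. The \emph{box norm} of a function $\Phi:Q\to\mathbb C$ is defined by
\[
\|\Phi\|_\square^{2^t}=\E_{q^0,q^1\in Q}\prod_{\omega\in\{0,1\}^t}\mathcal C^{|\omega|}\Phi(q^\omega),\qquad q^\omega:=(q_1^{\omega_1},\dots,q_t^{\omega_t}),
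\]
where $\mathcal C$ is complex conjugation. A \emph{cylinder intersection} is a subset $C\subset Q$ defined by conditions each of which is independent of at least one coordinate. One application of the Cauchy--Schwarz inequality in each coordinate gives
\begin{equation}\label{eq:box}
|\E\,\one_C\Phi|\leq\|\Phi\|_\square.
\end{equation}

We put $L:=\log\log X$ and assume that $X$ is large. Implied constants, and positive constants denoted by $\eta$, may depend on $k$, $m$, and two integers $b$ and $c$ fixed in \S\ref{S:boxes}. A quantity is \emph{negligible} if it is $O(\exp(-\eta L^4))$. It stays negligible when we take a fixed root or multiply by $\exp(O(L^2))$. For $Y\geq\exp(L^{10})$, the \emph{interval at $Y$} is $(Y,(1+e^{-L})Y]$.

\begin{lemma}\label{lem:cheb}
Let $1<m'\mid m$ and $Y\geq\exp(L^{10})$. Let $k'/k$ be a Galois extension of bounded degree such that $\mu_{m'}\subset k'$ and $k'/k(\mu_p)$ is a $p$-extension. Assume that the sum of $\log\Nm\fq$ over the primes ramified in $k'/k$ is $O(L^{-4}\log Y)$. Then there are at least $Y^{1/2}$ primes $\fr$ with $\Nm\fr\equiv1\bmod m'$ and norm in the interval at $Y$. For a class function $\Psi$ on $\Gal(k'/k)$ with $|\Psi|\leq1$, the average of $\Psi(\mathrm{Frob}_\fr)$ over these primes differs negligibly from the average of $\Psi$ over $\Gal(k'/k(\mu_{m'}))$.
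\end{lemma}

\begin{proof}
The absolute discriminant $D$ of $k'$ satisfies $\log D\ll L^{-4}\log Y$. By \cite[Thm.~1.1]{TZ19}, for $x\geq Y$ the number of primes of norm at most $x$ with Frobenius in a conjugacy class $C$ is
\[
\frac{|C|}{[k':k]}\big(\mathrm{Li}(x)+O(\mathrm{Li}(x^{\beta}))\big)\Big(1+O\big(e^{-\eta\log x/\log D}+e^{-\eta\sqrt{\log x}}\big)\Big),
\]
where $\beta$ is a possible exceptional simple real zero of $\zeta_{k'}$. By \cite[Thm.~3]{Sta74}, $\beta$ is a zero of the zeta function of an intermediate field of degree at most $2$ over $k$. Such a field lies in $k(\mu_p)$, so $\beta\leq1-\eta$. The relative error is therefore negligible, and passing to the interval at $Y$ multiplies it by $O(e^L)$.
\end{proof}

\section{Presentations with varying ramification}\label{S:pres}

\subsection{One free group for all ramification sets}
Let $\cG_\fq$ be the Galois group of the maximal pro-$p$ extension of $k_\fq$. We fix a map $\cG_\fq\to G_k(p)$ by choosing a prime above $\fq$, and put $n_\fq=\dim U_\fq/U_\fq^p$. Choose a Frobenius lift $\sigma_\fq\in\cG_\fq$, and inertia elements $\tau_{\fq,1},\dots,\tau_{\fq,n_\fq}$ that correspond to a basis of $U_\fq/U_\fq^p$ under local reciprocity. These elements generate $\cG_\fq$. If $\fq\nmid p$, then $n_\fq\leq1$, with equality if and only if $\Nm\fq\equiv1\bmod p$. In that case we drop the second index, and the only relation is $\sigma_\fq\tau_\fq\sigma_\fq^{-1}=\tau_\fq^{\Nm\fq}$.

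Since $1<[k(\mu_p):k]<p$, no field $k(\alpha^{1/p})$ of degree $p$ is Galois over $k$. Hence
\begin{equation}\label{eq:kummer}
\text{if $\alpha\in k^\times$ is a $p$th power in an abelian extension of $k$, then $\alpha\in k^{\times p}$.}
\end{equation}
Let $h=\dim\Cl(k)/p\Cl(k)$. Let $V\subset k^\times/k^{\times p}$ consist of the classes all of whose valuations are divisible by $p$, so that $\dim V=u+h$. By \eqref{eq:kummer} and Chebotarev's theorem, we can fix a set $\Sigma$ of $u+h$ primes $\fv$ with $\Nm\fv\equiv1\bmod m$ such that
\begin{equation}\label{eq:Sigma}
V\longrightarrow\bigoplus_{\fv\in\Sigma}U_\fv/U_\fv^p\quad\text{is an isomorphism.}
\end{equation}
We also fix a set $\Xi$ of $h$ primes with $n_\fq=0$ whose classes form a basis of $\Cl(k)/p\Cl(k)$. Let $\cP$ be the set of primes $\fq\notin\Sigma$ with $n_\fq>0$.

For a finite set $S\subset\cP$, let $F_S$ be the free pro-$p$ group on
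\[
\cX_S:=\{\xi_\fq:\fq\in\Xi\}\cup\{x_{\fq,i}:\fq\in S,\ 1\leq i\leq n_\fq\}.
\]
We map $F_S$ to $G_{S\cup\Sigma}(k)(p)$ by $\xi_\fq\mapsto\sigma_\fq$ and $x_{\fq,i}\mapsto\tau_{\fq,i}$. Class field theory gives an exact sequence
\[
V\to\bigoplus_{\fq\in S\cup\Sigma}U_\fq/U_\fq^p\to G_{S\cup\Sigma}(k)(p)^{\rm ab}\otimes\F_p\to\Cl(k)\otimes\F_p\to0,
\]
so by \eqref{eq:Sigma} the set $\cX_S$ maps to a minimal generating set. Let $F=\varprojlim F_S$, where the transition maps kill the extra generators. Then $F$ surjects onto $G_k(p)$. We choose, once and for all, lifts
\[
y_\fq\in F\ \text{ of }\sigma_\fq\quad(\fq\in\cP\cup\Sigma),\qquad x_\fv\in F\ \text{ of }\tau_\fv\quad(\fv\in\Sigma).
\]
A homomorphism on $F_S$ is also regarded as a homomorphism on $F$. We call it \emph{Galois} if it factors through $G_{S\cup\Sigma}(k)(p)$.

\begin{lemma}\label{lem:local}
A homomorphism $f$ from $F_S$ to a finite $p$-group is Galois if and only if, for each $\fq\in S\cup\Sigma$, the assignment $\tau_{\fq,i}\mapsto f(x_{\fq,i})$, $\sigma_\fq\mapsto f(y_\fq)$ defines a homomorphism on $\cG_\fq$.
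\end{lemma}

\begin{proof}
By \eqref{eq:Sigma}, no nontrivial element of $V$ is a local $p$th power at all primes of $\Sigma$. Thus the Shafarevich--Koch obstruction group of $S\cup\Sigma$ vanishes. Under this condition, the kernel of a minimal presentation of $G_{S\cup\Sigma}(k)(p)$ is normally generated by the local relators at $S\cup\Sigma$; see \cite[Thm.~1.1]{Liu22} or \cite[Ch.~11]{Koc02}.
\end{proof}

For homomorphisms to $\Gamma$, the conditions at $\Sigma$ are empty. Hence restriction gives a bijection
\begin{equation}\label{eq:param}
\Hom(G_k,\Gamma)\xrightarrow{\ \sim\ }\Gamma^{\Xi}\times\bigoplus_{\fq\in\cP}\Hom(U_\fq,\Gamma).
\end{equation}

A \emph{marked prime of level $m'$}, where $1<m'\mid m$, is a pair $\bq=(\fq,a)$ with $\fq\in\cP$, $\Nm\fq\equiv1\bmod m'$, $1\leq a<m'$ and $p\nmid a$. We put $\tau_\bq=\tau_\fq^a$ and $x_\bq=x_\fq^a$. Whenever a prime is marked, these elements replace $\tau_\fq$ and $x_\fq$ as generators. Giving a character $U_\fq\to\Gamma$ of order $m'$ is the same as giving a marking of level $m'$, namely the one for which $\tau_\bq\mapsto m/m'$.

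\subsection{The words attached to a $\Gamma$-extension}\label{SS:words}
Let $\chi$ be a $\Gamma$-extension, and let $S$ be the set of its ramified primes in $\cP$. To each $\fq\in S\cup\Sigma$ we attach $n_\fq$ words in the letters $x_{\fq,1},\dots,x_{\fq,n_\fq},y_\fq$.
\begin{itemize}
\item If $\chi$ is unramified at $\fq$, so that $\fq\in\Sigma$, we take the word $x_\fq$.
\item Otherwise, let $z$ be the first of these letters for which $\chi(z)$ generates $\chi(\cG_\fq)$. For each other letter $z'$ we take the word $z'z^{-t}$, where $t\geq0$ is minimal with $\chi(z')=t\chi(z)$.
\end{itemize}
Let $W$ be the list of all these words. The first letter of each word occurs in no other word, and
\begin{equation}\label{eq:count}
|W|=|\cX_S|-h+|\Sigma|=|\cX_S|+u.
\end{equation}

\begin{lemma}\label{lem:words}
For $G\in\cV$, the set $\Sur(G_\chi,G)$ is in bijection with the set of surjections $f:F_S\to G$ such that $\pi\circ f=\chi$ and $f(w)=1$ for all $w\in W$.
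\end{lemma}

\begin{proof}
A homomorphism $\varphi:G_k(p)\to G$ lifting $\chi$ factors through $G_\chi$ if and only if it is unramified wherever $\chi$ is, and $\pi$ is injective on $\varphi(\cG_\fq)$ at each ramified prime $\fq$. Such a map kills the words, because $\chi$ does.

Conversely, let $f$ lift $\chi$ and kill the words, and let $\fq$ be ramified. Since $G\in\cV$, the map $\pi$ sends $\langle f(z)\rangle$ isomorphically to $\chi(\cG_\fq)$. The composite of $\chi|_{\cG_\fq}$ with the inverse isomorphism agrees with $f$ on all letters at $\fq$. At an unramified $\fv\in\Sigma$ we have $f(x_\fv)=1$. So $f$ is Galois by Lemma~\ref{lem:local}, and it has the required local behavior.
\end{proof}

\subsection{Linking numbers}
For a generator $x$ and $y\in F$, let $\ell(x,y)\in\Z_p$ be the exponent sum of $x$ in $y$. That is, $\ell(x,\cdot)$ sends $x$ to $1$ and all other generators to $0$. For a marked prime $\br$ of level $m'$, the homomorphism $\chi_\br:=\ell(x_\br,\cdot)\bmod m'$ is Galois. It is ramified at $\fr$, unramified outside $\Sigma\cup\{\fr\}$, and split at $\Xi$. For a finite set $T\subset\cP$, we let $\cY_T$ be the set of letters $y_\fq$ ($\fq\in T\cup\Sigma$) and $x_\fv$ ($\fv\in\Sigma$).

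\begin{lemma}\label{lem:link}
Let $Y\geq\exp(L^{10})$, and let $P$ be the set of marked primes of level $m'$ with norm in the interval at $Y$. Assume $\sum_{\fq\in T}\log\Nm\fq\ll L^{-4}\log Y$. Let $\psi:G_k\to\frac1m\Z/\Z$ be unramified outside $T\cup\Sigma$, and let $\beta\in(\Z/m'\Z)^{\cY_T}$. If $\beta\neq0$, or if $\psi$ is nontrivial on $G_{k(\mu_{m'})}$, then
\[
\E_{\br\in P}\,e\Big(\psi(\sigma_\fr)+\frac1{m'}\sum_{y\in\cY_T}\beta_y\,\ell(x_\br,y)\Big)
\]
is negligible.
\end{lemma}

\begin{proof}
Let $E$ be the group of $(T\cup\Sigma\cup\Xi)$-units of $k$. For $\alpha\in E$, record the exponent of $\sigma_\fq$ in the local Artin symbol of $\alpha$ at each $\fq\in T\cup\Sigma$, and the exponent of $\tau_\fv$ at each $\fv\in\Sigma$. This defines a map $E/E^{m'}\to(\Z/m'\Z)^{\cY_T}$ of free $\Z/m'\Z$-modules, both of rank $|T|+2|\Sigma|$. Suppose that the image of $\alpha$ vanishes modulo $p$. Then its valuations outside $\Xi$ are divisible by $p$, and so are those at $\Xi$, by the choice of $\Xi$. Thus $\alpha\in V$, and $\alpha$ is a $p$th power by \eqref{eq:Sigma}. So the map is an isomorphism.

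Let $\alpha$ map to $\beta$. By Artin reciprocity, $\sum_y\beta_y\chi_\br(y)$ is minus the value of $\chi_\br$ on $\alpha\in U_\fr$. As the marking of $\fr$ varies, $\chi_\br|_{U_\fr}$ runs over all surjections to $\Z/m'\Z$. Let $\kappa_\alpha:G_{k(\mu_{m'})}\to\mu_{m'}$ be the Kummer character of $\alpha$. The average of the summand over the markings is then the value at $\mathrm{Frob}_\fr$ of the $G_k$-invariant function $e(\psi)\,\E_\vartheta\,\vartheta\circ\kappa_\alpha$, where $\vartheta$ runs over the faithful characters of $\mu_{m'}$.

By Lemma~\ref{lem:cheb}, it suffices to show that each character $e(\psi)\cdot\vartheta\circ\kappa_\alpha$ of $G_{k(\mu_{m'})}$ is nontrivial. If one is trivial, then $k(\mu_{m'},\alpha^{1/m'})$ is abelian over $k$, and repeated use of \eqref{eq:kummer} gives $\alpha\in E^{m'}$. Then $\beta=0$ and $\psi$ is trivial on $G_{k(\mu_{m'})}$, contrary to assumption.
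\end{proof}

\section{Boxes of $\Gamma$-extensions}\label{S:boxes}

We fix integers $b\geq0$ and $c\geq1$. The groups that we consider will have order at most $p^c$. The integer $b$ is needed only to exclude groups outside $\cV$, and may be taken to be $0$ on a first reading.

\subsection{Good boxes}
For $\chi\in\Hom(G_k,\Gamma)$, let $\hgt(\chi)$ be the product of the norms of its ramified primes $\fq\in\cP$ with $\fq\nmid p$. We call a prime \emph{small} if its norm is at most $\exp(L^{10})$, and we partition $(\exp(L^{10}),\infty)$ into consecutive intervals of the form defined in \S\ref{S:notation}.

A \emph{box} is specified by the components in \eqref{eq:param} at $\Xi$ and at the small primes, by intervals of the partition at $Y_1<\dots<Y_n$, and by levels $m_1,\dots,m_n$. It is the set $P_1\times\dots\times P_n$, where $P_j$ consists of the marked primes of level $m_j$ with norm in the interval at $Y_j$. We identify a point $(\bq_1,\dots,\bq_n)$ with the character $\chi$ that has the specified components, satisfies $\chi(\tau_{\bq_j})=m/m_j$, and is unramified at all other primes that are not small. Let $T$ be the set of its small ramified primes in $\cP$. Two indices $j<i$ are \emph{separated} if $\log Y_i\geq L^4\log Y_j$.

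\begin{definition}
A box is \emph{good} if the following hold.
\begin{itemize}
\item We have $n\leq\eta^{-1}L$ and $|T|\leq\sqrt L$, and each index is separated from all but at most $\sqrt L$ indices.
\item There are disjoint sets of indices $\cL_0,\cL_1,\dots,\cL_c,\cU$, each of size at least $\eta L$, such that $m_j=p$ on $\cL_0$ and $m_j=m$ on the other sets, and such that $\log\log Y_j$ lies in $[L/5,2L/5]$ on each $\cL_\nu$ and in $[3L/5,4L/5]$ on $\cU$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:good}
If $\eta$ is small enough, all but a proportion $o(1)$ of the characters with $\hgt(\chi)\leq X$ lie in good boxes on which $\hgt\leq X$ throughout.
\end{lemma}

\begin{proof}
By \eqref{eq:param}, the generating Dirichlet series of $\hgt$ is a constant multiple of
\[
\prod_{\fq\in\cP,\ \fq\nmid p}\big(1+(\gcd(m,\Nm\fq-1)-1)(\Nm\fq)^{-s}\big).
\]
Its coefficients at rational primes have mean value $\kappa\geq(p-1)/[k(\mu_p):k]\geq1$. By Chebotarev's and Wirsing's theorems \cite{Wir61}, the number of characters with $\hgt\leq X$ is asymptotic to a positive multiple of $X(\log X)^{\kappa-1}$.

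For a set $\mathcal Q$ of marked primes of norm at most $X$, let $\omega_{\mathcal Q}(\chi)$ count the members of $\mathcal Q$ occurring in $\chi$. The upper bound for sums of nonnegative multiplicative functions \cite[Thm.~III.3.5]{Ten15} shows that, for $z\in\{1/2,2\}$, the mean of $z^{\omega_{\mathcal Q}}$ is
\[
\ll\exp\Big((z-1)\sum_{\bq\in\mathcal Q}\frac1{\Nm\fq}\Big).
\]
Taking $z=1/2$ gives the second condition outside a proportion $o(1)$, and taking $z=2$ gives the bound on $n$. The sum is $O(\log L)$ for the small primes, and also for the primes with $\log\log\Nm\fq$ in a window of length $10\log L$. Each such set therefore contains more than $\sqrt L$ ramified primes with probability at most $2^{-\sqrt L}L^{O(1)}$. A union bound over $O(L)$ windows completes the first condition.

Since $\kappa\geq1$, the proportion of characters with two ramified primes $\fq,\fq'$ in one interval is $\ll\sum(\Nm\fq\Nm\fq')^{-1}\ll Le^{-L}$. Finally, $\hgt$ varies by a factor $1+O(Le^{-L})$ on a good box, so the good boxes that straddle $X$ account for a proportion $o(1)$.
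\end{proof}

\subsection{The linking matrix}
From now on we fix a good box and choose $\chi$ uniformly in it. All estimates are uniform in the box. We write $x_j=x_{\bq_j}$ and $y_j=y_{\fq_j}$, and regard
\[
\cX:=\cX_T\cup\{x_1,\dots,x_n\},\qquad\cY:=\cY_T\cup\{y_1,\dots,y_n\}
\]
as fixed sets of letters. A map from $\cX$ to a finite $p$-group then defines a homomorphism on $F_S$ at every point of the box. We have $|\cX_T|,|\cY_T|=O(\sqrt L)$.

The \emph{linking matrix} is $\Lambda=(\ell(x,y))_{x\in\cX,\,y\in\cY}$, where the row $x_j$ is read modulo $m_j$ and the rows in $\cX_T$ modulo $m$. It takes $\exp(O(L^2))$ values. It determines all the values $\chi(y)=\sum_x\ell(x,y)\chi(x)$, and hence the list of words $W$. We index this list in the same way throughout the box, and write $w_i$ for the word at $\fq_i$. Thus
\begin{equation}\label{eq:wi}
w_i=y_ix_i^{-t}\ \text{ if }\chi(y_i)\in\langle m/m_i\rangle,\qquad w_i=x_iy_i^{-t}\text{ with }p\mid t\ \text{ otherwise.}
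\end{equation}
The first case always holds when $m_i=m$, and $w_i=y_i$ when $\chi(y_i)=0$. We call $\ell(x_j,y_i)$ a \emph{distant entry} if $i$ and $j$ are separated.

\begin{lemma}\label{lem:random}
The following hold up to negligible errors in total variation.
\begin{enumerate}
\item The distant entries are uniform, mutually independent, and independent of the collection of all other entries.
\item The entries $\ell(x_j,y)$ with $j\in\cU$ and $y\in\cY_T$ are uniform and independent.
\item If $\psi:\cX\to\F_p$ is nonzero and supported on $\cX_T$, the values $\psi(y_j)$ with $j\in\cL_0$ are uniform and independent.
\end{enumerate}
\end{lemma}

\begin{proof}
In (2) and (3), the data attached to $j$ depend only on $\bq_j$, and their nontrivial Fourier coefficients are negligible by Lemma~\ref{lem:link}. For (3), note that $m_j=p$ and that a character of order $p$ is nontrivial on $G_{k(\mu_p)}$.

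For (1), we must bound each Fourier coefficient of $\Lambda$ that involves a distant entry, say one belonging to the pair $j<i$. Fix all coordinates other than $\bq=\bq_j$ and $\br=\bq_i$. The character is then a function of $\bq$, times a function of $\br$, times
\[
\Phi(\bq,\br)=e\big(a\,\ell(x_\bq,y_\fr)/m_j+a'\ell(x_\br,y_\fq)/m_i\big),
\]
where $(a,a')\in\Z/m_j\Z\times\Z/m_i\Z$ is nonzero. By Cauchy--Schwarz, the fourth power of the absolute value of its average is at most $\E_{\bq,\bq'}|\E_\br\Phi(\bq,\br)\overline{\Phi(\bq',\br)}|^2$. The terms with $\fq=\fq'$ form a negligible proportion. The others are negligible by Lemma~\ref{lem:link} for the set $\{\fq,\fq'\}$, because $a(\chi_\bq-\chi_{\bq'})$ is ramified at $\fq$ when $a\neq0$.
\end{proof}

We will use this lemma for at most $\exp(O(L))$ events at a time, so we suppress its error terms. Part (1) has the following consequence. Let $f=(\chi,\psi):\cX\to\Gamma\times\F_p^t$, and consider the indices $i$ such that the $f(x_j)$ with $j$ separated from $i$ generate $\Gamma\times\F_p^t$. Then
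\begin{equation}\label{eq:columns}
\text{given the non-distant entries, the $f(y_i)$ for these $i$ are uniform and independent.}
\end{equation}

\subsection{Generic linking matrices}
Fix a set $I\subset\cL_0$ of $b$ indices, and put
\[
\theta:=\big((\chi(x_\fv))_{\fv\in\Sigma},(\chi(y_j))_{j\in I}\big)\in\Gamma^{|\Sigma|+b},\qquad I_\theta:=\{j\in I:\chi(y_j)=0\}.
\]
For $j\in I_\theta$, the letter $x_j$ occurs in no word. A \emph{solution} is a homomorphism $\psi:F_S\to\F_p$ that kills every word. For example, $\chi\bmod p$ is a solution. A \emph{syzygy} with values in $\F_p^t$ is a vector $a\in(\F_p^t)^W$ such that
\begin{equation}\label{eq:syz}
\sum_{w\in W}\ell(x,w)\,a_w=0\qquad\text{for all }x\in\cX\setminus\{x_j:j\in I_\theta\}.
\end{equation}
We write $a_i$ for $a_{w_i}$. All these notions depend only on $\Lambda$.

\begin{definition}
We call $\Lambda$, or $\chi$, \emph{generic} if the following hold.
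\begin{itemize}
\item[(G1)] No nonzero syzygy has $a_i=0$ for all $i\in\cU$.
\item[(G2)] No nonzero solution has $\psi(x_i)=0$ for all $i\in\cU$.
\item[(G3)] For every syzygy $a$ with values in $\F_p^t$, $t\leq c$, every nonzero solution $\psi$, and every $1\leq\nu\leq c$, there is $j\in\cL_\nu$ with $a_j=0$ and $\psi(x_j)\neq0$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:generic}
The probability that $\Lambda$ is not generic is $O(e^{-\eta L})$. Each fixed moment of the number of solutions is at most $e^{O(\sqrt L)}$.
\end{lemma}

\begin{proof}
We first record one estimate for syzygies and one for solutions.

Abelianize the words formally and write $\sum_wa_ww=\sum_{x\in\cX}\alpha_xx+\sum_{y\in\cY}\beta_yy$. Then \eqref{eq:syz} reads $\alpha_x+\sum_y\ell(x,y)\beta_y=0$. A syzygy with $\beta=0$ has $\alpha=0$, and so it is zero. Fix $a\in(\F_p^t)^W$ and a set $N$ of $t$ indices, and condition on all entries except the distant entries in the columns $y_i$, $i\in N$. We claim that
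\begin{equation}\label{eq:rows}
\Pr\big(a\text{ is a syzygy and }(\beta_{y_i})_{i\in N}\text{ is a basis of }\F_p^t\big)\leq p^{-tn+O(\sqrt L)}.
\end{equation}
Indeed, each of the $m^t$ possible values of $(\chi(y_i))_{i\in N}$ determines the words, and hence $\alpha$ and $\beta$. The equations then determine $\ell(x_j,y_i)$ modulo $p$ for all $i\in N$ and all $j\notin I$ separated from $N$. So the claim follows from Lemma~\ref{lem:random}(1).

Next, fix $\psi:\cX\to\F_p$ and indices $j,j'$ such that the values of $(\chi,\psi)$ at $x_j$ and $x_{j'}$ generate $\Gamma\times\F_p$. For $i$ separated from $j$ and $j'$, the event $\psi(w_i)=0$ depends only on the column $y_i$. By \eqref{eq:wi} and \eqref{eq:columns}, these events are independent, with probabilities $\varpi_i(\psi(x_i))$, where
\begin{equation}\label{eq:pi}
\varpi_i(v)=\frac{m_i}{mp}+\Big(1-\frac{m_i}m\Big)\one_{v=0},\qquad\sum_{v\in\F_p}\varpi_i(v)=1.
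\end{equation}
In particular, $\varpi_i=1/p$ when $m_i=m$.

\emph{Condition (G1).} It suffices to consider $t=1$. Let $a\neq0$ be a syzygy vanishing on $\cU$. If $\beta$ is supported on $\cY_T$, then $\sum_{y\in\cY_T}\ell(x_i,y)\beta_y=0$ for all $i\in\cU$. By Lemma~\ref{lem:random}(2), such a $\beta\neq0$ exists with probability at most $p^{|\cY_T|-|\cU|}$. Otherwise some $\beta_{y_i}$ is nonzero. Summing \eqref{eq:rows} over $i$ and over the $p^{|W|-|\cU|}$ vectors $a$ gives the bound $p^{-|\cU|+O(\sqrt L)}$.

\emph{Condition (G2).} Let $\psi\neq0$ vanish on $\cU$. If $\psi(x_j)\neq0$ for some index $j$, we apply \eqref{eq:pi} with any $j'\in\cU$. Summing over $j$ and $\psi$ again gives $p^{-|\cU|+O(\sqrt L)}$. If $\psi$ is supported on $\cX_T$, it fails to be a solution as soon as $\chi(y_i)=0$ and $\psi(y_i)\neq0$ for some $i\in\cL_0$. By Lemma~\ref{lem:random}(3), and by \eqref{eq:columns} applied to $\chi$, a solution of this kind exists with probability at most $p^{|\cX_T|}(1-\frac{p-1}{mp})^{|\cL_0|}$.

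\emph{Condition (G3).} We may assume (G1) and (G2), and that the values of $a$ span $\F_p^t$. By (G1), there is $N\subset\cU$ such that the vectors $\beta_{y_i}=a_i$, $i\in N$, form a basis. Suppose first that $\psi$ is a multiple of $\chi\bmod p$. Then failure means that $a_j\neq0$ for all $j\in\cL_\nu$, which by \eqref{eq:rows} has probability at most $p^{O(\sqrt L)}(1-p^{-t})^{|\cL_\nu|}$.

Otherwise, since $\chi(x_i)=1$ on $\cU$, (G2) gives $j,j'\in\cU$ with $\psi(x_j)\neq\psi(x_{j'})$. We apply \eqref{eq:pi} to the columns outside $N$ and then \eqref{eq:rows} to the columns in $N$. A given tuple $(a,\psi,N,j,j')$ thus occurs with probability at most $p^{-tn+O(\sqrt L)}\prod_i\varpi_i(\psi(x_i))$, where the product omits $O(\sqrt L)$ indices, none of them in $\cL_\nu$. Summing over the tuples that violate (G3), one index at a time, gives
\[
p^{O(\sqrt L)}\big(1-(p-1)p^{-t-1}\big)^{|\cL_\nu|}.
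\]
All these bounds are $O(e^{-\eta L})$.

\emph{Moments.} Let $D$ be the dimension of the space of $\F_p$-valued syzygies. As $|W|\geq|\cX|$, there are at most $p^D$ solutions. The kernel of $a\mapsto(\beta_{y_i})_{i\leq n}$ on this space has dimension at most $|\cY_T|$. So if $D\geq|\cY_T|+t$, at least half of the $t$-tuples of syzygies have independent images. Summing \eqref{eq:rows} over all $a$ and $N$ gives $\E\,p^{tD}\leq p^{O(\sqrt L)}$.
\end{proof}

\section{Frobenius elements in nilpotent quotients}\label{S:higher}

In this section, $G$ is a $p$-group of order at most $p^c$ and nilpotency class $s\geq2$, and we assume that $A:=\gamma_s(G)$ is killed by $p$. We extend each character $A\to\mathbb C^\times$ by zero to a function on $G$. In particular, the trivial character becomes the indicator function of $A$.

\begin{proposition}\label{prop:key}
Fix a value $\Lambda_0$ of the linking matrix, with list of words $W$, a map $f:\cX\to G$, and characters $(a_w)_{w\in W}$ of $A$. Suppose that there are indices $j_0\in\cU$ and $j_\nu\in\cL_\nu$ for $1\leq\nu\leq s$ such that $a_{j_1},\dots,a_{j_s}$ are trivial and
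\[
a_{j_0}\big([f(x_{j_1}),\dots,f(x_{j_s})]\big)\neq1.
\]
Then the average over the box of
\begin{equation}\label{eq:summand}
\one_{\Lambda=\Lambda_0}\prod_{w\in W}a_w(f(w))
\end{equation}
is negligible.
\end{proposition}

We fix all coordinates except those at $j_0,\dots,j_s$, and rename these variables $\bq_0,\dots,\bq_s$. Put $J=\{0,\dots,s\}$.

\subsection{The leading term}
For $D\subset J$, let $\rho_D$ be the endomorphism of $F_S$ that kills $x_{\bq_\nu}$ for $\nu\in D$ and fixes the other generators. For a fixed $y\in F$, the element $f(\rho_Dy)$ does not depend on the variables in $D$.

The Magnus expansion sends each generator $x$ of $F_S$ to $1+\sX_x$ in the ring of non-commutative power series over $\Z_p$. We write $\sX_\nu$ for the variable attached to $x_{\bq_\nu}$. Recall that $\gamma_t(F_S)$ consists of the elements whose expansion is $1$ plus terms of degree at least $t$, and that the degree $t$ term identifies $\gamma_t(F_S)/\gamma_{t+1}(F_S)$ with the module of homogeneous Lie polynomials of degree $t$. This is the pro-$p$ completion of the Magnus--Witt theorem \cite[Ch.~5]{MKS66}.

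\begin{lemma}\label{lem:brunn}
Let $\emptyset\neq D\subset J$. Every $y\in F_S$ can be written as $y=\partial_Dy\cdot y'$, where $y'$ is a universal word in the elements $\rho_{D'}y$ with $\emptyset\neq D'\subset D$, and $\partial_Dy\in\gamma_{|D|}(F_S)$. The degree $|D|$ term of $\partial_Dy$ is a Lie polynomial that is multilinear in the $\sX_\nu$, $\nu\in D$.
\end{lemma}

\begin{proof}
Put $\partial_\nu y=y\,(\rho_{\{\nu\}}y)^{-1}$, and let $\partial_D$ be the composite of the $\partial_\nu$, $\nu\in D$, in increasing order. Then $\partial_Dy$ is $y$ times a word of the required form. The map $\rho_{\{\nu\}}$ commutes with every $\partial_{\nu'}$ and kills the image of $\partial_\nu$. So it kills $\partial_Dy$ for each $\nu\in D$. Hence every nonconstant monomial in the expansion of $\partial_Dy$ contains all the $\sX_\nu$ with $\nu\in D$.
\end{proof}

Let $B$ be a nonconstant monomial in $\sX_1,\dots,\sX_s$ without repeated variables. For $y\in F$, let $\varepsilon(B,y)\in\F_p$ be the coefficient of $B$ in the expansion of $y$, reduced modulo $p$. It depends only on $y$ and on those $\bq_\nu$ for which $\sX_\nu$ occurs in $B$.

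Consider the entries of $\Lambda$ and the quantities $f(\rho_Dy)$ and $\varepsilon(B,y)$, for $y\in\cY$, as functions of $(\bq_0,\dots,\bq_s)$. We call those that are independent of at least one variable the \emph{lower data}. Their common level sets are called \emph{cells}. There are $\exp(O(L^2))$ cells, and each is a cylinder intersection.

\begin{lemma}\label{lem:leading}
There is a linear form $\lambda$ on the $\F_p$-span of the monomials $B$ of degree $s$, with $\lambda([\sX_1,\dots,\sX_s])\neq0$, such that on each cell \eqref{eq:summand} equals a constant of modulus at most $1$ times $e(\Theta/p)$, where
\[
\Theta:=\sum_{\deg B=s}\lambda(B)\,\varepsilon(B,y_{\fq_0}).
\]
\end{lemma}

\begin{proof}
Each entry of $\Lambda$ involves at most two of the $s+1\geq3$ variables, so $\Lambda$ is constant on a cell. If $y\in\cY$ is not one of $y_{\fq_0},\dots,y_{\fq_s}$, we apply Lemma~\ref{lem:brunn} with $D=J$. As $\gamma_{s+1}(G)=1$, we see that $f(y)$ is constant on a cell. For $y=y_{\fq_\nu}$ we take $D=J\setminus\{\nu\}$. On a cell, $f(y)$ is then a constant times $f(\partial_Dy)\in A$.

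By \eqref{eq:wi}, the word at $j_\nu$ has the form $y_{\fq_\nu}x_{\bq_\nu}^{-t}$. For $\nu\geq1$, the function $a_{j_\nu}$ is invariant under $A$. So on a cell \eqref{eq:summand} is a constant times $a_{j_0}(f(\partial_Dy_{\fq_0}))$, where $D=\{1,\dots,s\}$.

The map $a_{j_0}\circ f$ induces a character of order dividing $p$ on the multilinear Lie polynomials in $\sX_1,\dots,\sX_s$, and it is nontrivial on $[\sX_1,\dots,\sX_s]$. These Lie polynomials are spanned by the brackets $[\sX_1,\sX_{\nu_2},\dots,\sX_{\nu_s}]$, and the only monomial of such a bracket that begins with $\sX_1$ is $\sX_1\sX_{\nu_2}\cdots\sX_{\nu_s}$. They therefore form a direct summand of the span of the monomials $B$ of degree $s$, and the character extends to a character $e(\lambda(\cdot)/p)$ of this span.

Finally, a monomial $B$ of degree $s$ does not occur in $\rho_{D'}y$ for $\emptyset\neq D'\subset D$. So the coefficient of $B$ in $\partial_Dy_{\fq_0}$ is, modulo $p$, the sum of $\varepsilon(B,y_{\fq_0})$ and a universal polynomial in the $\varepsilon(B',y_{\fq_0})$ with $\deg B'<s$. The latter are lower data.
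\end{proof}

\subsection{Cancellation on a cell}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
By Lemma~\ref{lem:leading}, it suffices to show that $\E\,\one_Ce(\Theta/p)$ is negligible for each cell $C$. Write $\bq=(\bq_1,\dots,\bq_s)$.

\emph{Step 1: passing to cubes.} We apply \eqref{eq:box} in the variables $\bq$, and H\"older's inequality in $\bq_0$. This gives
\[
|\E\,\one_Ce(\Theta/p)|^{2^s}\leq\E_{\bb}\,\E_{\bq_0,\bq}\,\one_{\text{cube}\subset C}\;e(\Delta\Theta/p).
\]
Here $\bb=(\bb_1,\dots,\bb_s)$ is a second copy of $\bq$. The cube consists of the $2^s$ points obtained from $(\bq_0,\bq)$ by replacing some of the $\bq_\nu$, $\nu\geq1$, by $\bb_\nu$, and $\Delta$ is the alternating sum over the cube. The terms in which $\fq_\nu=\fb_\nu$ for some $\nu$ are negligible. Fix $\bb$, and let $C_\bb$ be the set of $(\bq_0,\bq)$ such that $\fq_\nu\neq\fb_\nu$ for all $\nu$ and the cube lies in $C$. This is a cylinder intersection in the $s+1$ variables $(\bq_0,\bq)$. It remains to bound $\E\,\one_{C_\bb}e(\Delta\Theta/p)$.

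\emph{Step 2: the governing homomorphism.} Consider the quotient of $\F_p\langle\sX_1,\dots,\sX_s\rangle$ by all monomials with a repeated variable. Its elements with constant term $1$ form a finite $p$-group $\mathsf U$. The elements $1+v$, with $v$ homogeneous of degree $s$, form a central subgroup $\mathsf Z$. When $\fq_\nu\neq\fb_\nu$ for all $\nu$, we define $\phi_\bq:F\to\mathsf U$ by
\[
x_{\bq_\nu}\mapsto1+\sX_\nu,\qquad x_{\bb_\nu}\mapsto1-\sX_\nu\qquad(1\leq\nu\leq s),
\]
sending all other generators to $1$. The coefficient of $B$ in $\phi_\bq(y)$ is the alternating sum of $\varepsilon(B,y)$ over the choices of $\bq_\nu$ or $\bb_\nu$ for the variables occurring in $B$.

Let $(\bq_0,\bq)\in C_\bb$. The lower data are constant on the cube, so their alternating sums over faces of positive dimension vanish. This has three consequences.
\begin{itemize}
\item For $\fv\in\Sigma$, we have $\phi_\bq(x_\fv)=\phi_\bq(y_\fv)=1$.
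\item For $\nu\geq1$ and $y\in\{y_{\fq_\nu},y_{\fb_\nu}\}$, every monomial of $\phi_\bq(y)-1$ contains $\sX_\nu$. Hence $\phi_\bq(y)$ commutes with $1\pm\sX_\nu$, which has order $p$.
\item We have $\phi_\bq(y_{\fq_0})=1+v\in\mathsf Z$ with $\lambda(v)=\Delta\Theta$.
\end{itemize}
By the first two statements and Lemma~\ref{lem:local}, $\phi_\bq$ is Galois.

Define a class function $\Psi$ on $\mathsf U$ by $\Psi(1+v)=e(\lambda(v)/p)$ on $\mathsf Z$ and $\Psi=0$ elsewhere. Call $\bq$ \emph{admissible} if $\phi_\bq$ is defined and Galois. Put $\Phi(\bq_0,\bq)=\Psi(\phi_\bq(\sigma_{\fq_0}))$ for admissible $\bq$, and $\Phi(\bq_0,\bq)=0$ otherwise. Then $\Phi=e(\Delta\Theta/p)$ on $C_\bb$, and \eqref{eq:box} gives
\[
|\E\,\one_{C_\bb}e(\Delta\Theta/p)|^{2^{s+1}}\leq\E_{\bq^0,\bq^1}\Big|\E_{\bq_0}\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}\Phi(\bq_0,\bq^\omega)\Big|^2.
\]
The cell no longer appears on the right.

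\emph{Step 3: Chebotarev's theorem.} We may assume that all the $\bq^\omega$ are admissible and, at a negligible cost, that $\fq_\nu^0\neq\fq_\nu^1$ for all $\nu$. Let $k'$ be the compositum of $k(\mu_m)$ and the fields cut out by the $\phi_{\bq^\omega}$. The product above is the value at $\mathrm{Frob}_{\fq_0}$ of the class function
\[
\Psi':=\prod_\omega\mathcal C^{|\omega|}\,\Psi\circ\phi_{\bq^\omega}
\]
on $\Gal(k'/k)$. Let $g\in\Gal(k'/k)$ be the commutator of lifts of $\tau_{\bq^0_1},\dots,\tau_{\bq^0_s}$. It fixes $\mu_m$ because $s\geq2$. We have $\phi_{\bq^0}(g)=1+[\sX_1,\dots,\sX_s]$. For $\omega\neq0$, the map $\phi_{\bq^\omega}$ kills one of the $\tau_{\bq_\nu^0}$, and hence kills $g$. Therefore translation by $g$ multiplies $\Psi'$ by $e(\lambda([\sX_1,\dots,\sX_s])/p)\neq1$, and $\Psi'$ has average $0$ on $\Gal(k'/k(\mu_m))$.

The degree of $k'$ is bounded. Apart from $\Sigma$ and the primes above $p$, it is ramified only at $3s$ primes, each with $\log\Nm\fq\ll e^{2L/5}$, whereas $\log Y_{j_0}\geq e^{3L/5}$. So the average over $\bq_0$ is negligible by Lemma~\ref{lem:cheb}.
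\end{proof}

\section{Moments of $G_\chi$}\label{S:moments}

\subsection{Moments on a box}
Let $G\in\cV$, and let $v=(v_j)_{j\in I}$ be elements of $G$ with $\pi(v_j)=m/p$. Let $N_G(\chi)$ be the number of surjections $f:F_S\to G$ that lift $\chi$, kill all words, and satisfy $f(x_j)=v_j$ for $j\in I_\theta$. When $b=0$, Lemma~\ref{lem:words} gives $N_G(\chi)=\#\Sur(G_\chi,G)$.

\begin{proposition}\label{prop:box}
Assume $|G|\leq p^c$, and let $\theta_0\in\Gamma^{|\Sigma|+b}$. Uniformly over good boxes,
\[
\E\big(N_G\,\one_{\rm generic}\,\one_{\theta=\theta_0}\big)=m^{-|\Sigma|-b}\,|H|^{-u-|I_{\theta_0}|}+o(1).
\]
\end{proposition}

\begin{proof}
We use induction on the nilpotency class of $G$.

\textbf{Case I: $G$ is abelian.} By Lemma~\ref{lem:V}, $G=\Gamma\times\F_p^t$, and we write $f=(\chi,\psi)$. Call $f$ \emph{spread} if $G$ is generated both by the $f(x_j)$ with $j\in\cU$ and by those with $j\in\cL_1$. Let $N'$ count the spread maps among those counted by $N_G$. By (G2), and by (G3) with $a=0$, we have $N'=N_G$ when $\chi$ is generic. By Lemma~\ref{lem:generic} and Cauchy--Schwarz, the non-generic $\chi$ contribute $o(1)$ to the mean of $N'$. So it suffices to compute $\E(N'\one_{\theta=\theta_0})$.

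For a fixed spread map $f:\cX\to G$, the values $f(y)$, $y\in\cY$, are uniform and independent in $G$. For $y\in\cY_T$ this follows from Lemma~\ref{lem:random}(2). These values depend only on non-distant entries, and \eqref{eq:columns} applies to the remaining ones, because every index is separated from all of $\cU$ or from all of $\cL_1$.

We may therefore treat the letters in $\cY$ as independent uniform elements of $G$. Their $\Gamma$-components determine the words, and give $\theta=\theta_0$ with probability $m^{-|\Sigma|-b}$. Given these components, the conditions on the $\F_p^t$-components of all the letters are $|W|+|I_{\theta_0}|$ independent linear equations. If we sum over all $\psi:\cX\to\F_p^t$, the expected number of maps is thus
\[
p^{t(|\cX|-|W|-|I_{\theta_0}|)}=|H|^{-u-|I_{\theta_0}|},
\]
by \eqref{eq:count}. The values $\psi(x_j)$ with $j\in\cU\cup\cL_1$ are free parameters of this linear system, so the maps that are not spread contribute $o(1)$.

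\textbf{Case II: $G$ has class $s\geq2$.} The group $A=\gamma_s(G)$ is central and contained in $H$, so it is killed by $p$. Put $\bar G=G/A\in\cV$. Fix a generic value $\Lambda_0$ of $\Lambda$ with $\theta=\theta_0$. On the set $\Lambda=\Lambda_0$, orthogonality of characters gives
\[
N_G=|A|^{-|W|}\sum_{a\in\widehat A^{\,W}}\ \sum_f\ \prod_{w\in W}a_w(f(w)).
\]
Here characters are extended by zero as in \S\ref{S:higher}, and $f$ runs over the maps $\cX\to G$ that lift $\chi$, generate $G$, and take the prescribed values on $I_{\theta_0}$. As $A\subset[G,G]$, a map generates $G$ if and only if it generates $\bar G$. So the trivial $a$ contributes $|A|^{-u-|I_{\theta_0}|}N_{\bar G}$, where $N_{\bar G}$ is defined using the images of the $v_j$.

Let $a$ be nontrivial. Multiplying $f(x)$ by $z\in A$, for a generator $x$ whose value is not prescribed, multiplies the product by $\prod_wa_w(z)^{\ell(x,w)}$. Hence the sum over $f$ vanishes unless $a$ is a syzygy with values in $\widehat A$, which we now assume.

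Consider a map $f$ for which the product is nonzero somewhere on the set $\Lambda=\Lambda_0$. At such a point all the $f(w)$ lie in $A$. So the composite of $f$ with any nonzero homomorphism $G\to\F_p$ is a nonzero solution for $\Lambda_0$. By (G3), for each $1\leq\nu\leq s$ the elements $f(x_j)$ with $j\in\cL_\nu$ and $a_j$ trivial generate $G$. By (G1), $a_{j_0}$ is nontrivial for some $j_0\in\cU$. The $s$-fold commutator is multilinear on $G^{\rm ab}$, and its values generate $A$. We can therefore choose $j_1,\dots,j_s$ as in Proposition~\ref{prop:key}, and the triple $(\Lambda_0,a,f)$ contributes a negligible amount to the mean.

There are $\exp(O(L^2))$ such triples. So the mean for $G$ differs negligibly from $|A|^{-u-|I_{\theta_0}|}$ times the mean for $\bar G$, and the induction is complete.
\end{proof}

\begin{proposition}\label{prop:notV}
Let $G\notin\cV$ be a group over $\Gamma$ with $|G|\leq p^c$. Uniformly over good boxes, the probability that $\Sur(G_\chi,G)\neq\emptyset$ is $o(1)$.
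\end{proposition}

\begin{proof}
We may assume that every proper quotient of $G$ over $\Gamma$ lies in $\cV$. Choose a central subgroup $Z\subset H$ of order $p$, and put $\bar G=G/Z$ and $\bar H=H/Z$. By Lemma~\ref{lem:V}(1), there is $g\in G$ with $\pi(g)=m/p$ and $g^p\neq1$. No element of $gZ$ has order $p$.

For $j\in I$, the element $\tau_{\bq_j}$ has order $p$ in $G_\chi$. So a surjection $G_\chi\to G$ induces a surjection $f$ onto $\bar G$ with $f(x_j)\neq gZ$ for all $j\in I_\theta$. We sum Proposition~\ref{prop:box} for $\bar G$ over the $(|\bar H|-1)^{|I_{\theta_0}|}$ possible tuples of values, and then over $\theta_0$. Together with Lemma~\ref{lem:generic}, this bounds the probability by
\[
\E_{\theta_0}\Big(1-\frac1{|\bar H|}\Big)^{|I_{\theta_0}|}+o(1)=\Big(1-\frac1{m|\bar H|}\Big)^b+o(1).
\]
Neither the event nor the notion of a good box depends on $b$, so we may let $b$ tend to infinity.
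\end{proof}

\subsection{Moments in the family}

\begin{proof}[Proof of Theorem~\ref{thm:moments}]
Choose $c$ with $p^c\geq|G|^2$ for all $G\in\mathcal S$, and take $b=0$. The \emph{type} of $\chi$ is the collection of its restrictions to the inertia groups at $\Sigma$ and at the primes above $p$. There are finitely many types. On a given type, the norm of the conductor is a constant multiple of $\hgt$. So it suffices to treat the characters of one type with $\hgt(\chi)\leq X$.

The part of the type above $p$ is constant on boxes and is equidistributed by \eqref{eq:param}. The part at $\Sigma$ is $\theta$, which is asymptotically equidistributed on each good box by Proposition~\ref{prop:box} for $G=\Gamma$. So each type has positive proportion. By Lemmas~\ref{lem:good} and \ref{lem:generic}, we may restrict to the generic characters in good boxes on which $\hgt\leq X$. All of these characters are surjective.

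Over those of the given type, Proposition~\ref{prop:box} shows that $\#\Sur(G_\chi,G)$ has mean $|H|^{-u}+o(1)$ for every $G\in\cV$ of order at most $p^c$. A pair of surjections onto $G$ is a surjection onto a subgroup of $G\times_\Gamma G$. So for $G\in\mathcal S\cap\cV$, the second moment of $\#\Sur(G_\chi,G)$ is bounded.

Finally, we remove the characters for which $G_\chi$ surjects onto a member of $\mathcal S\setminus\cV$. By Proposition~\ref{prop:notV}, they form a proportion $o(1)$. By the bound on second moments, their removal does not change the other limits.
\end{proof}

\section{The limiting distribution}\label{S:dist}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $G\notin\cV$, the density is $0$ by Theorem~\ref{thm:moments}. Let $G\in\cV$. For $\varphi\in\Sur(G_\chi,G)$, put $n(\varphi)=\dim\Hom(\ker\varphi,\F_p)^{G_\chi}$. This is finite because $G_\chi$ is finitely generated, and it is $0$ if and only if $\varphi$ is an isomorphism. For $n\geq1$, the Gaussian binomial coefficients satisfy
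\[
\sum_{j=0}^{t}(-1)^jp^{\binom j2}\binom nj_p=(-1)^tp^{\binom{t+1}2}\binom{n-1}t_p.
\]
Hence $|\Aut(G)|\,\one_{G_\chi\simeq G}$ lies between any two consecutive partial sums of
\begin{equation}\label{eq:IE}
\sum_{j\geq0}(-1)^jp^{\binom j2}\sum_\varphi\binom{n(\varphi)}j_p.
\end{equation}

For $z\in H^2(G,\F_p)^j$, let $G_z$ be the corresponding central extension of $G$ by $\F_p^j$. A surjection $G_\chi\to G_z$ determines a surjection $\varphi$ and an invariant surjection $\ker\varphi\to\F_p^j$. Conversely, such a pair determines $z$ by pushout, and it comes from exactly $|\Hom(G,\F_p^j)|$ surjections onto $G_z$. Thus
\[
\sum_\varphi\binom{n(\varphi)}j_p=\frac1{p^{j\,d(G)}|\GL_j(\F_p)|}\sum_z\#\Sur(G_\chi,G_z).
\]
By Lemma~\ref{lem:V}(1), $G_z\in\cV$ if and only if $z$ splits over every subgroup of order $p$ not contained in $H$. There are $p^{j\,r(G)}$ such classes. By Theorem~\ref{thm:moments}, outside a set of density $0$, the mean of each partial sum of \eqref{eq:IE} tends to the corresponding partial sum of
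\[
|H|^{-u}\sum_{j\geq0}\frac{(-1)^jp^{\,j(r(G)-d(G)-u)}}{(p-1)(p^2-1)\cdots(p^j-1)}
=|H|^{-u}\prod_{i\geq1}\big(1-p^{\,r(G)-d(G)-u-i}\big).
\]
The last equality is Euler's identity. This proves that the density is $\delta(G)$.

It remains to show that no mass escapes. There are at most $2^t$ isomorphism classes of $R$-modules $M$ of order $p^t$. If $G_\chi$ surjects onto $M\rtimes\Gamma$, then it does so in at least $p^t$ ways, by Lemma~\ref{lem:V}(3). By Theorem~\ref{thm:moments}, the $\chi$ that admit such a surjection have upper density at most $(2/p)^t$.

By Lemma~\ref{lem:V}(4), there is $t'$ such that every $G\in\cV$ with $|H|=p^{t'}$ has $|H^{\rm ab}|\geq p^t$, and hence has a quotient $M\rtimes\Gamma$ with $|M|=p^t$. If $H_\chi$ is infinite or has order at least $p^{t'}$, then $G_\chi$ has a quotient over $\Gamma$ with $|H|=p^{t'}$. There are finitely many such groups, so outside a set of density $0$ this quotient lies in $\cV$. Therefore the groups with $|H|<p^{t'}$ have total density at least $1-(2/p)^t$. Letting $t$ tend to infinity completes the proof.
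\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(1) The moments of $G_\chi/[H_\chi,H_\chi]$ are $|H|^{-u}$ for the groups in $\cV$ with $H$ abelian, and $0$ for all others. By Theorem~\ref{thm:main}, this quotient lies in $\cV$ with density $1$, and it is then determined by the module $H_\chi^{\rm ab}$. We repeat the first part of the preceding proof for $G=M\rtimes\Gamma$. By Lemma~\ref{lem:V}(3), the classes in $H^2(G,\F_p)$ that now contribute correspond to the elements of $\Ext^1_R(M,\F_p)$. Since $R$ is a discrete valuation ring with residue field $\F_p$, this space has dimension $\dim M\otimes_R\F_p=d(G)-1$. So $r(G)$ is replaced by $d(G)-1$, which gives the formula.

(2) Let $G=\Gamma\times\F_p^2$, so that $d(G)=3$ and $H^2(G,\F_p)=\bigwedge^2H^1(G,\F_p)\oplus\Ext(G,\F_p)$. The first summand vanishes on cyclic subgroups. The second is dual to $G[p]$, which is generated by its elements outside $H$. So $r(G)=3$ and
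\[
\delta(G)=\frac{\prod_{i\geq1}(1-p^{-i})}{p^2|\GL_2(\F_p)|}.
\]
This is $1-1/p$ times the density in (1) for $M=\F_p^2$.

(3) By Razmyslov's theorem \cite{Raz71}, for $p\geq5$ there is a finite group $B$ of exponent $p$ and derived length at least $t$. By Theorem~\ref{thm:moments}, outside a set of density $0$ the number $\#\Sur(G_\chi,B\times\Gamma)$ has a positive limiting mean and a bounded second moment. So $H_\chi$ surjects onto $B$ for a positive proportion of $\chi$. By Theorem~\ref{thm:main}, the density in question exists, and almost all of these groups $H_\chi$ are finite.
\end{proof}

\begin{remark}\label{rmk:model}
Let $m=p$. Map the free pro-$p$ product of $n$ copies of $\Gamma$ onto $\Gamma$ by the identity on each factor, and take its quotient by $n+u$ independent Haar random elements of the kernel. The expected number of surjections from this quotient onto $G$ is $|H|^{-n-u}$ times the number of generating $n$-tuples of elements of order $p$ above $1\in\Gamma$. As $n\to\infty$, this tends to $|H|^{-u}$ if $G\in\cV$ and to $0$ otherwise. The proof of Theorem~\ref{thm:main} uses only these moments, so the random groups converge in distribution to $\delta$.
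\end{remark}

\end{document}
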